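\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\Kh}{\widehat K}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathscr H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}

\title{Logarithm laws for individual unipotent orbits\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a one-parameter unipotent flow on
$\SL_d(\mathbb F_q((t^{-1})))/\SL_d(\mathbb F_q[t])$, with $d\ge3$. For every
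starting point, we determine the scale down to which a long piece of orbit is
equidistributed, up to an error in the exponent that tends to $0$ as the
characteristic grows. This scale is an explicit minimum over rational
subalgebras. We deduce a logarithm law for the approach of every orbit to almost
every point. The main step is a formula for the measure of the neighborhoods of
an arbitrary polynomial trajectory. We give an application to pairs formed by a
ternary quadratic form and a linear form.
\end{abstract}

\section{Introduction}

The logarithm laws of Sullivan \cite{Su} and Kleinbock--Margulis \cite{KM2}
describe how fast almost every orbit of a diagonal flow enters small sets. For
unipotent flows, almost sure laws are due to Athreya--Margulis \cite{AM} and
Kelmer--Yu \cite{KY}, among others. Ghosh--Gorodnik--Nevo \cite{GGN} found the
best possible rate of density of almost every lattice orbit in many homogeneous
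varieties.

In view of Ratner's theorems \cite{Ra}, one wants a law for \emph{each}
unipotent orbit. Athreya--Paulin \cite{AP} proved one for the cusp excursions of
horospheres in negative curvature, including the Bruhat--Tits tree of $\SL_2$
over a field of Laurent series. Their rate is a universal constant, corrected by
a Diophantine exponent of the starting point. For translations of tori, the
transference theorem of Bugeaud--Laurent \cite{BL} gives the rate at which each
orbit approaches almost every point. For non-horospherical unipotent subgroups of
semisimple groups, individual orbits are known to equidistribute at a polynomial
rate in several real groups (see Lindenstrauss--Mohammadi--Wang--Yang
\cite{LMWY} and \cite{LMY}), with exponents that are not claimed to be sharp. In
positive characteristic, special cases of Ratner's qualitative theorems are
proved in \cite{EG,EM,Mo}. Here we find the exponent for all orbits, over
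function fields of large characteristic.

\medskip
Let $k=\mathbb F_q$ have characteristic $p$. Let $A=k[t]$, $K=k(t)$,
$\Kh=k((t^{-1}))$ with $|t|=q$, and $\OO=k[[t^{-1}]]$. Fix $d\ge3$, and let
$$G=\SL_d(\Kh),\quad \Gamma=\SL_d(A),\quad X=G/\Gamma,\quad
\g=\mathfrak{sl}_d,\quad N=d^2-1.$$
Let $\mu$ be the $G$-invariant probability measure on $X$. Norms are supremum
norms. For $r\ge1$, let $G_r=\{g\in G:\|g-1\|\le q^{-r}\}$. The $G_r$-orbits are
the balls of radius $q^{-r}$ for an ultrametric distance $\dist\le1$ on $X$.

Let $\HH$ be the set of Lie subalgebras $\h$ of $\g(K)$ whose elements have
trace zero on every $\h$-invariant subspace of $\overline K{}^d$. In
characteristic zero, this condition describes the Lie algebras of the algebraic
groups with unipotent radical, which are the groups occurring in Ratner's
theorems. For a subspace $\h$ of $\g(K)$, let $w_\h$ be a generator of the top
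exterior power of the $A$-module $\h\cap\g(A)$. The group $G$ acts on the
exterior algebra of $\g(\Kh)$ by the adjoint representation.

Assume that $p>2d$. Let $e\in\g(\Kh)$ be nilpotent with $\|e\|=1$, let
$u_s=\exp(se)$, and let $U_n=\{u_s:|s|\le q^n\}$. For $x=g\Gamma$, put
$$H_n(\h)=\max_{u\in U_n}\|ug\,w_\h\|,\qquad
\Delta_n(\h)=\max_{u\in U_n}\|e\wedge ug\,w_\h\|.$$
As in \cite{LMMS}, these numbers measure the height of the periodic orbit
attached to $\h$ and how far $U_nx$ drifts from it. With $c_\h$ the codimension
of $\h$, define
$$\rho_n(x)=\min_{\h\in\HH,\ \h\ne\g}\ \max\Big\{0,\
\frac{\log_qH_n(\h)}{c_\h},\ \frac{n+\log_q\Delta_n(\h)}{c_\h-1}\Big\}.$$
Here $c_\h\ge2$ if $p$ is large (Lemma \ref{algebraic}). The term $\h=0$ equals
$n/(N-1)$, which is the bound given by counting balls. The other terms are the
Diophantine corrections.

\begin{theo}\label{loglaw}
For every $\ep>0$, there is $p_0=p_0(d,\ep)$ such that if $p\ge p_0$, then for
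every $e$ as above, for every $x\in X$ and for $\mu$-almost every $y\in X$,
$$\limsup_{n\to+\infty}\ \Big|\frac{-\log_q\dist(U_nx,\,y)}{n}
-\frac{\rho_n(x)}{n}\Big|\le\ep.$$
\end{theo}

This follows from a threshold for equidistribution. Let $\nu_n$ be the image
under $u\mapsto ux$ of the Haar probability measure of $U_n$.

\begin{theo}\label{cutoff}
For every $\ep>0$, there are $p_0,\delta>0$, depending only on $d$ and $\ep$,
such that the following holds if $p\ge p_0$, for all $e$ and $x$, all large
enough $n$ and all integers $r\ge1$.
\begin{enumerate}
\item If $r\le\rho_n(x)-\ep n$, then $\sum_B|\nu_n(B)-\mu(B)|\le q^{-\delta n}$,
where $B$ ranges over all the balls of radius $q^{-r}$ in $X$.
\item If $r\ge\rho_n(x)+\ep n$, then the balls of radius $q^{-r}$ which meet
$U_nx$ have total measure at most $q^{-\delta n}$.
\end{enumerate}
\end{theo}

Thus periodic orbits are the only obstruction to equidistribution, all the way
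down to the scale $T^{-1/(\dim G-1)+\ep}$ for an orbit of length $T$. The main
step is Theorem \ref{volume}, which computes the measure of every neighborhood of
every polynomial trajectory, in any number of variables.

\medskip
Here is an application. Let $d=3$, $Q_0(v)=v_2^2-2v_1v_3$ and $L_0(v)=v_3$. The
set $\mathcal P=\{(Q_0,L_0)\circ g:g\in G\}$ is a $7$-dimensional manifold. Its
elements are pairs $(Q,L)$ whose plane $L=0$ is tangent to the cone $Q=0$. The
values of such pairs over $\mathbb R$ were studied by Dani--Margulis \cite{DM}.

\begin{theo}\label{pairs}
Let $\ep>0$ and $p\ge p_0(\ep)$. Let $(Q,L)\in\mathcal P$. Assume that no nonzero
$\Kh$-linear combination of $Q$ and $L^2$ has coefficients in $K$, and that for
every $\eta>0$,
\begin{equation}\label{dioph}
\inf_{v\in A^3-\{0\}}\ \|v\|^\eta\max\{|Q(v)|,\ \|v\|\,|L(v)|\}>0.
\end{equation}
Then for almost every $(Q',L')\in\mathcal P$, the supremum of the numbers
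$\omega$ such that
$$\|(Q,L)\circ\gamma-(Q',L')\|\le\|\gamma\|^{-\omega}$$
has infinitely many solutions $\gamma\in\SL_3(A)$ lies between $\frac1{14}-\ep$
and $\frac1{14}$.
\end{theo}

The proofs go as follows. The times at which a trajectory visits a given ball are
parametrized by the $k$-points of a variety of exponentially bounded degree. Its
tangent spaces are governed by a vector bundle on $\mathbb P^1$, as for spaces of
rational curves (compare \cite{BS}). We show that the positive part of this
bundle is an element of $\HH$ which does not depend on the time. This adapts the
Grauert--M\"ulich principle (compare \cite{LRT}) and the arguments of Miyaoka
\cite{Mi} and Bogomolov--McQuillan \cite{BM} on positive foliations. The
resulting upper bounds are turned into equidistribution by a spectral argument,
in the spirit of Sarnak--Xue \cite{SX}. As the acting group is amenable, this
needs a chain of compact subgroups rather than a single spectral gap.

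The loss $\ep$ comes from B\'ezout's inequality, and we do not remove it. We
also do not obtain the rate of approach to a prescribed target, such as the
cusp.

\section{Background on lattices and vector bundles}

The norm $\|P\|$ of a polynomial map $P$ is the largest norm of its coefficients.
For $P$ defined over $\Kh$ and of degree less than $q$, it is the maximum of
$\|P(z)\|$ for $z$ with coordinates in $\OO$. If $J$ is a compact subgroup of
$G$, then $P_J$ denotes averaging over $J$, acting on functions or measures on
$X$. When $J$ is open, we identify the averaged measure with its density with
respect to $\mu$. Averages over compact groups are written $\E$.

\medskip\noindent\textbf{Reduction theory.}
Let $G_0=\SL_d(\OO)$. The group $G$ is the disjoint union of the sets
$G_0t^\lambda\Gamma$, where
$t^\lambda=\operatorname{diag}(t^{\lambda_1},\dots,t^{\lambda_d})$, with
$\lambda_1\ge\dots\ge\lambda_d$ and $\sum\lambda_i=0$. The $q^{\lambda_i}$ are
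the successive minima of the corresponding lattices. The group
$\Gamma_\lambda=\Gamma\cap t^{-\lambda}G_0t^\lambda$ consists of the $k$-points
of a connected algebraic group of rank $d-1$. If $m_\lambda$ is its dimension,
then $\#\Gamma_\lambda\ge2^{-d}q^{m_\lambda}$ and
$m_\lambda\ge\lambda_1-\lambda_d$. Let $\vol$ be the Haar measure of $G$ inducing
$\mu$. From $1=\sum_\lambda\vol(G_0)/\#\Gamma_\lambda$ we get
\begin{equation}\label{volGr}
\vol(G_r)=q^{-Nr+O_d(1)}.
\end{equation}

\noindent\textbf{Vector bundles.}
Fix an algebraically closed extension $\Omega$ of $k$ of infinite transcendence
degree. Let $\OO_\Omega=\Omega[[t^{-1}]]$ and $\Kh_\Omega=\Omega((t^{-1}))$. An
$\OO_\Omega$-lattice $\LL$ in $\g(\Kh_\Omega)$, glued to $\g(\Omega[t])$, defines
a vector bundle $\T$ on $\mathbb P^1_\Omega$, with
$$H^0(\T)=\g(\Omega[t])\cap\LL,\qquad
H^1(\T)=\g(\Kh_\Omega)/(\g(\Omega[t])+\LL).$$
It is a sum of line bundles of degrees $a_1\ge\dots\ge a_N$. We have
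$h^1(\T)=\sum\max\{0,-a_i-1\}$ and $h^0(\T)-h^1(\T)=\deg\T+N$. A subspace $W$ of
$\g(\Omega(t))$ defines a subbundle, and we denote the quotient bundle by $\T/W$.

\medskip\noindent\textbf{Polynomial estimates.} We use four known results.

(B) Let $Y\subset\overline k{}^a$ be defined by polynomials of degree at most
$b$. The degrees of its irreducible components add up to at most $b^a$. The
closure of a linear image of an irreducible variety has at most the same degree.
An irreducible affine variety of dimension $m$ and degree $\Delta$ has at most
$\Delta q^m$ points with coordinates in $k$. These are forms of B\'ezout's
inequality \cite{He}.

(S) The order of vanishing of a nonzero polynomial of degree $b$ over $k$,
averaged over $k^a$, is at most $b/q$ \cite{DKSS}.

(R) If $P$ is a nonzero polynomial of degree at most $b$ in $a$ variables over
$\Kh$, then $|P|\le\theta\|P\|$ on a proportion $O(\theta^{1/ab})$ of $\OO^a$
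\cite[\S2]{KT}.

(N) Let $\psi:\Kh\to\operatorname{GL}_N(\Kh)$ be polynomial of degree at most
$b$, and let $0<\theta_0<1$. Assume that for every nonzero primitive submodule
$\Lambda$ of $A^N$, the covolume of $\psi(z)\Lambda$ is at least $\theta_0$ for
some $z\in\OO$. Then $\psi(z)A^N$ has a nonzero vector of norm at most $\theta$
only for a proportion $O((\theta/\theta_0)^\alpha)$ of the $z\in\OO$, where
$\alpha=\alpha(N,b)>0$. This is the nondivergence theorem of Kleinbock--Margulis
\cite{KM1}, in the version of \cite{KT,Gh}.

The implied constants in (R) and (N) depend only on $a,b,N,q$. The next lemma is
a variant of results of Nori \cite{No}.

\begin{lemm}\label{algebraic}
There is $C=C(d)$ such that if $p>C$, every $\h\in\HH$ is the Lie algebra of a
smooth $K$-subgroup of $\SL_d$ defined by equations of degree at most $C$, and
$c_\h\ne1$.
\end{lemm}

\begin{proof}
Consider first a subalgebra satisfying the trace condition over a field of
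characteristic $0$. Over the algebraic closure, its radical acts by scalars on
each composition factor, and these scalars vanish. So the radical consists of
nilpotent matrices, and the subalgebra is algebraic. Its codimension is not $1$,
since $d\ge3$.

If the lemma failed, there would be counterexamples for $C=1,2,\dots$, with
$p\to+\infty$. The trace condition is a constructible condition on a basis,
defined over $\mathbb Z$. Hence an ultraproduct of the counterexamples satisfies
it. This ultraproduct has codimension different from $1$, and is the Lie algebra
of a smooth group given by finitely many equations. By \L o\'s's theorem,
equations of the same degrees then work for infinitely many of the
counterexamples, a contradiction.
\end{proof}

\section{Destabilizing subalgebras}\label{sec:destab}

In this section and the next one, $\phi:\Kh^M\to G$ is a polynomial map of degree
at most $b$, and $r\ge1$ is an integer. The letter $C$ denotes positive constants
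depending only on $d,M,b$, and $p$ is larger than such a constant. Put
$\ell=r+\log_q\|\phi\|$ and $R=2d\ell$. For a subspace $\h$ of $\g(K)$, define
\begin{equation}\label{defV}
V_\h=\max_{I\subset\{1,\dots,M\}}\ q^{-(c_\h-\#I)r}\,
\Big\|\,\phi\,w_\h\wedge\bigwedge_{i\in I}(\partial_i\phi)\phi^{-1}\Big\|.
\end{equation}

Let $\xi_i=\phi^{-1}\partial_i\phi$. For $z\in\OO_\Omega^M$, consider the lattices
$$\KK_z=\Ad(\phi(z))^{-1}\,t^{-r}\g(\OO_\Omega),\qquad
\LL_z=\KK_z+\sum_i\OO_\Omega\,\xi_i(z),$$
and let $\T_z$ be the bundle defined by $\LL_z$. As
$\|\phi^{-1}\|\le\|\phi\|^{d-1}$, the congruence $y\equiv z\bmod t^{-R}$ implies
that $\phi(y)\phi(z)^{-1}\equiv1\bmod t^{-r}$, that $\KK_y=\KK_z$ and that
$\LL_y=\LL_z$. We also have $t^{-R}\xi_i(z)\in\KK_z$.

Let $W\subset\g(\Omega(t))$ be a subspace of codimension $c$, with primitive
Pl\"ucker vector $w$. Exterior multiplication by $w$ identifies $\det(\T_z/W)$
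with the line bundle defined by $w\wedge\bigwedge^c\LL_z$. Therefore
\begin{equation}\label{degree}
q^{\deg(\T_z/W)}=\max_I\ q^{-(c-\#I)r}\,\Big\|\,\phi(z)w\wedge
\bigwedge_{i\in I}\partial_i\phi(z)\,\phi(z)^{-1}\Big\|.
\end{equation}
The right hand side is $\|P_W(z)\|$ for a polynomial map $P_W$ of degree at most
$b_1=Ndb$.

Call $z$ \emph{generic} if the $MR$ coefficients of $z\bmod t^{-R}$ are
algebraically independent over $k$. In that case $\|P(z)\|=\|P\|$ for every $P$
with coefficients algebraic over $\Kh$. In particular
$V_\h=q^{\deg(\T_z/\h)}$. The generic classes modulo $t^{-R}$ form one orbit
under $\operatorname{Aut}(\Omega/k)$. So the degrees $a_1\ge\dots\ge a_N$ of
$\T_z$, and the number $h=h^1(\T_z)$, are the same for all generic $z$.

\begin{prop}\label{destab}
There is $\h\in\HH$ such that for every generic $z$, the subbundle $\W$ of $\T_z$
defined by $\h$ has summands of degree at least $1$, and $\T_z/\W$ has summands
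of degree at most $Nb_1$. Moreover,
\begin{equation}\label{hV}
V_\h\le q^{-h+C},\qquad\text{and}\qquad V_{\mathfrak w}\ge q^{-h-N}\
\text{ for every subspace }\mathfrak w\subset\g(K).
\end{equation}
\end{prop}

\begin{proof}
Put $a_0=+\infty$ and $a_{N+1}=-\infty$. Let $j$ be the largest index such that
$a_j\ge1$ and $a_j-a_{j+1}>b_1$. Then $a_i\le Nb_1$ for $i>j$. For generic $z$,
let $W_z\subset\g(\Omega(t))$ be spanned by the first $j$ summands of $\T_z$. If
$W'\ne W_z$ has dimension $j$, its determinant maps nontrivially to a summand of
$\bigwedge^j\T_z$ other than the top one. Hence
\begin{equation}\label{gap}
\deg(\T_z/W')>\deg(\T_z/W_z)+b_1.
\end{equation}

\smallskip\noindent\emph{Step 1: $W_z$ does not depend on $z$.}
We show by descending induction on $i$ that $W_y=W_z$ whenever $y,z$ are generic
and $y\equiv z\bmod t^{-i}$. This holds for $i=R$. Assume it for $i+1$, fix $z$,
and let $P=P_{W_z}$. Then $\|P(y)\|=\|P(z)\|$ for all generic
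$y=z+t^{-i-1}y'$. Among these $y$, the reduction of $y'$ can be chosen outside
any given hypersurface of $\Omega^M$. So the polynomial
$y'\mapsto P(z+t^{-i-1}y')$ has norm $\|P(z)\|$. Hence
$y'\mapsto P(z+t^{-i}y')$ has norm at most $q^{b_1}\|P(z)\|$. For generic
$y\equiv z\bmod t^{-i}$, this says that
$\deg(\T_y/W_z)\le\deg(\T_y/W_y)+b_1$. By \eqref{gap}, $W_y=W_z$.

The common value of the $W_z$ is invariant under $\operatorname{Aut}(\Omega/k)$,
whose fixed field is $k$. It is thus spanned by a subspace $\h$ of $\g(K)$. Fix a
generic $z$.

\smallskip\noindent\emph{Step 2: $\h$ is a subalgebra.}
Let $E$ be the field of rational functions on $\Kh^M$, with the absolute value
extending the norm of polynomials, and let $\OO_E$ be its valuation ring.
Evaluation at $z$ embeds $E$ isometrically in $\Kh_\Omega$. The lattices
$\KK_z,\LL_z$ come from $\OO_E$-lattices $\KK,\LL$ in $\g(E)$.

Let $Y=\sum f_i\partial_i$ with $f_i\in\OO_E$, and put $\xi(Y)=\sum f_i\xi_i$.
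The derivation $Y$ preserves $\OO_E$. So the operator
$\nabla_Y=Y+\operatorname{ad}\xi(Y)=\Ad(\phi)^{-1}\circ Y\circ\Ad(\phi)$
preserves $\KK$. Take $\eta,\eta'\in\LL\cap\h_E$, and write $\eta=\xi(Y)+\kappa$
and $\eta'=\xi(Y')+\kappa'$ with $\kappa,\kappa'\in\KK$. The Maurer--Cartan
equation gives
$$Y\eta'-Y'\eta+[\eta,\eta']=\xi([Y,Y'])+\nabla_Y\kappa'-\nabla_{Y'}\kappa
+[\kappa,\kappa']\ \in\ \LL.$$
Since $\h$ is constant, $Y\eta'$ and $Y'\eta$ lie in $\h_E$. Thus
$[\eta,\eta']\in\LL+\h_E$, and the bracket defines a morphism of bundles
$\W\otimes\W\to\T_z/\W$. It vanishes, because $2a_j>a_{j+1}$.

\smallskip\noindent\emph{Step 3: the trace condition.}
As $a_j\ge1$, the space $W_z$ is spanned by elements $\eta$ of
$\g(\Omega[t])\cap t^{-1}\LL_z$. Let $v$ be a Pl\"ucker vector of an
$\h$-invariant subspace of $\overline K{}^d$. Then $\eta v=\beta v$, where the
trace $\beta$ is a sum of eigenvalues of $\eta$, hence is integral over
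$\Omega[t]$. Choose any embedding of $\overline{\Omega(t)}$ in an algebraic
closure of $\Kh_\Omega$ over $\Omega(t)$. Since $z$ is generic,
$$\|\phi(z)\xi_i(z)v\|=\|\partial_i(\phi v)(z)\|\le\|\phi v\|=\|\phi(z)v\|.$$
The same bound holds with $\xi_i(z)$ replaced by an element of $\KK_z$. So
$|\beta|<1$ for every embedding, and therefore $\beta=0$. Thus $\h\in\HH$.

Finally, $\log_qV_\h=\sum_{i>j}a_i\le-h+N^2b_1$. For every $\mathfrak w$, we have
$h\ge h^1(\T_z/\mathfrak w)\ge-\deg(\T_z/\mathfrak w)-N$. This proves \eqref{hV}.
\end{proof}

\section{Volumes of polynomial tubes}

\begin{theo}\label{volume}
There is $C=C(d,M,b)$ such that if $p>C$, then for all $\phi$ and $r$,
$$(q\,2^\ell)^{-C}\,\min_{\h\in\HH}V_\h\ \le\
\mu\big(G_r\,\phi(\OO^M)\,\Gamma\big)\ \le\ (q\,2^\ell)^{C}\,\min_{\h\in\HH}V_\h.$$
\end{theo}

The minimum is on the scale $q^{-O(\ell)}$, so the factor $2^{C\ell}$ is a small
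power when $q$ is large. By \eqref{hV}, we may replace the minimum by $q^{-h}$.

For $z\in\OO_\Omega^M$, let $Y_z$ be the affine $\Omega$-scheme of pairs
$(y,\gamma)$ with $y\in(\OO_\Omega/t^{-R})^M$, $\gamma\in\SL_d(\Omega[t])$ and
$$\phi(y)\,\gamma\,\phi(z)^{-1}\equiv1\bmod t^{-r}.$$
Over any ring of coefficients, this forces $\deg\gamma\le d\ell$. So $Y_z$ is
defined by equations of degree at most $C$ in at most $C\ell$ variables, namely
the coefficients of $y$ and $\gamma$.

Write the tangent vectors at $(y,\gamma)$ as $(\dot y,\eta\gamma)$. They form the
kernel of the map
$$(\OO_\Omega/t^{-R})^M\oplus\g(\Omega[t])\to\g(\Kh_\Omega)/\KK_y,\qquad
(\dot y,\eta)\mapsto\sum\dot y_i\,\xi_i(y)+\eta.$$
Its cokernel is $H^1(\T_y)$. The bundle defined by $\KK_y$ has degree $-Nr$, so
the index of this map is $D=MR-N(r-1)$. Hence
\begin{equation}\label{tangent}
\dim T_{(y,\gamma)}Y_z=D+h^1(\T_y).
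\end{equation}

\begin{lemm}\label{density}
Let $m\ge0$. Restrict the Haar probability measure of $\OO^M$ to
$\{y:h^1(\T_y)\le m\}$, and let $\nu$ be its image under $y\mapsto\phi(y)\Gamma$.
Then $\|P_{G_r}\nu\|_\infty\le(q\,2^\ell)^Cq^m$.
\end{lemm}

\begin{proof}
It suffices to bound the density at the points $\phi(z)\Gamma$ with $z\in\OO^M$.
There it equals $q^{-MR}/\vol(G_r)$ times the number of $k$-points $(y,\gamma)$
of $Y_z$ with $h^1(\T_y)\le m$. By \eqref{tangent}, these points lie on
components of dimension at most $D+m$. By (B), there are at most
$2^{C\ell}q^{D+m}$ of them. Now apply \eqref{volGr}.
\end{proof}

For the upper bound, we need almost all tangent vectors to come from actual
deformations. In characteristic $p$, this requires a proof.

\begin{lemm}\label{fibres}
For every $z\in\OO_\Omega^M$, the dimension of $Y_z$ at $(z,1)$ is at least
$D+h-C$.
\end{lemm}

\begin{proof}
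By upper semicontinuity of the dimension of fibers, we may assume that $z$ is
generic. Let $\h$ be given by Proposition \ref{destab}, let $c=c_\h$, and let
$\mathbf H$ be the group given by Lemma \ref{algebraic}.

\smallskip\noindent\emph{A smooth model at the finite places.}
The schematic closure $\mathcal H$ of $\mathbf H$ in $\SL_d$ over $A$ is a flat
group scheme. Its fibers, counted with multiplicities, have degree at most $C$.
The multiplicity of a nonreduced algebraic group over $\overline k$ is divisible
by $p$ \cite[Exp.~VII$_{\rm B}$, \S5]{SGA}. So $\mathcal H$ is smooth, and its Lie
algebra is $\h\cap\g(A)$.

\smallskip\noindent\emph{A smooth model at infinity.}
Parametrize $G_r$ by $x\mapsto\kappa(x)$, where $x\in\OO^N$ lists the entries of
$t^r(\kappa-1)$ other than the last diagonal one. This is a rational map whose
denominator is congruent to $1$ modulo $t^{-r}$. For $\zeta=(y,x)$, put
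$\Phi(\zeta)=\kappa(x)\phi(y)$. The map $\Phi$ is smooth over $\Kh$, and at each
integral point, $\Phi^{-1}d\Phi$ maps $\OO_\Omega^{M+N}$ onto $\LL_y$.

Give $E=\Kh(\zeta)$ the absolute value extending the norm of polynomials. Its
residue field is $k(\zeta)$. Let $F\subset E$ be the pullback under $\Phi$ of the
function field of $\SL_d/\mathbf H$, and let $\widetilde F$ be its residue field.
Choose coordinates $\zeta_J$ forming a transcendence basis of $k(\zeta)$ over
$\widetilde F$. They are algebraically independent over $F$, and $F(\zeta_J)$ has
residue field $\widetilde F(\zeta_J)$. Since
$\operatorname{trdeg}_k\widetilde F\le\operatorname{trdeg}_{\Kh}F=c$, it follows
that $\#J=M+N-c$ and $\operatorname{trdeg}_k\widetilde F=c$.

The degree $[E:F(\zeta_J)]$ is the degree of the projection $\zeta_J$ on
$\Phi^{-1}(g\mathbf H)$, for generic $g$. This variety is reduced, and has degree
at most $C$ by (B). Hence $[k(\zeta):\widetilde F(\zeta_J)]\le C<p$, and this
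extension is separable. Lift a separating transcendence basis of $\widetilde F$
over $k$ to $f=(f_1,\dots,f_c)$ in $F$. The reductions of the $f_i$ then have
linearly independent differentials.

Choose $\zeta_0=(z,x_0)\in\OO_\Omega^{M+N}$ whose reduction has algebraically
independent coordinates over $k$. Then $\mathcal F=\{f=f(\zeta_0)\}$ is smooth
over $\OO_\Omega$ along $\zeta_0$. Near $\zeta_0$, its generic fiber contains
$\Phi^{-1}(\Phi(\zeta_0)\mathbf H)$. Both are smooth of codimension $c$, so they
coincide there. In particular, $\Phi^{-1}d\Phi$ maps the tangent lattice of
$\mathcal F$ onto $\LL_z\cap\h_{\Kh_\Omega}$.

\smallskip\noindent\emph{Deformations.}
For a finite local $\Omega$-algebra $B$, let $\mathcal D(B)$ be the set of pairs
$$(\zeta,\gamma)\in\mathcal F(\OO_\Omega\otimes B)\times\mathcal H(B[t])$$
which lift $(\zeta_0,1)$ and satisfy $\Phi(\zeta)\gamma=\Phi(\zeta_0)$. Such a
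pair gives a $B$-point $(y,\gamma)$ of $Y_z$.

Let $B'\to B$ be a surjection whose kernel $I$ is killed by the maximal ideal. By
smoothness, $\zeta$ and $\gamma$ have lifts $\zeta'$ and $\gamma'$. Then
$\Phi(\zeta_0)^{-1}\Phi(\zeta')\gamma'$ is a point of $\mathbf H$ which is
trivial modulo $I$, that is, an element of $\h_{\Kh_\Omega}\otimes I$. Since
$H^1(\W)=0$, we have
$$\h_{\Kh_\Omega}=(\LL_z\cap\h_{\Kh_\Omega})+(\g(\Omega[t])\cap\h_{\Kh_\Omega}).$$
So this element can be removed by changing $\zeta'$ and $\gamma'$. Hence
$\mathcal D(B')\to\mathcal D(B)$ is onto.

Every tangent vector $(\dot y,\eta)$ of $Y_z$ at $(z,1)$ has
$\eta\in H^0(\T_z)$. Those with $\eta\in H^0(\W)$ form a subspace $T'$ of
codimension at most $h^0(\T_z/\W)\le C$. Each of them comes from a tangent vector
of $\mathcal D$: choose $\dot x$ with $\Phi^{-1}d\Phi(\dot y,\dot x)=-\eta$.
Lifting a basis of $T'$ order by order, we get a morphism from a formal affine
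space of dimension $\dim T'$ to $Y_z$ which is injective on tangent spaces. It is
a closed immersion of formal germs, and \eqref{tangent} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
The space $T_{(y,1)}Y_y$ is the kernel of a matrix with at most $C\ell$ columns,
whose entries are polynomials over $k$ of degree at most $C$ in the coefficients
of $y$. Take a nonzero minor of maximal size. It has degree at most $C\ell$, and
by \eqref{tangent} it vanishes at $y$ to order at least $h^1(\T_y)-h$. By (S), we
have $h^1(\T_y)\le h+C\ell/q$ for at least half of the $y\in\OO^M$. Since
$q^{1/q}\le2$, Lemma \ref{density} gives the lower bound.

For the upper bound, note that $\phi(\OO^M)$ meets $G_0t^\lambda\Gamma$ only if
$\max|\lambda_i|\le d\ell$. There are at most $2^{C\ell}$ such $\lambda$. Fix one.
Let $Z$ be the variety of pairs $(z,\gamma)$, with $z$ taken modulo $t^{-R}$ and
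$\gamma\in\SL_d(\overline k[t])$, such that $\phi(z)\gamma t^{-\lambda}$ is
integral. Let $\pi(z,\gamma)$ be the class of this matrix modulo $t^{-r}$.

Projecting to $z$ shows that $\dim Z\le MR+m_\lambda$. The fiber of $\pi$ through
$(z,\gamma)$ is a translate of $Y_z$. By Lemma \ref{fibres},
$$\dim\pi(Z)\le m_\lambda+Nr-h+C.$$
By (B), applied to the graph of $\pi$, the set $\pi(Z)$ has at most
$(q\,2^\ell)^Cq^{m_\lambda+Nr-h}$ points over $k$. The measure of the part of
$G_r\phi(\OO^M)\Gamma$ in $G_0t^\lambda\Gamma$ is at most this number times
$\vol(G_r)/\#\Gamma_\lambda$. This is at most $(q\,2^\ell)^Cq^{-h}$. Summing over
$\lambda$ finishes the proof.
\end{proof}

\section{Unipotent logarithm laws}

We now show that for an invariant measure, a density bound at one scale gives
equidistribution at a slightly coarser scale. In this section, implied constants
may depend on $q,d,\ep,e,x$, but not on $n$ or $r$.

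\begin{prop}\label{spectral}
Let $0<\ep<1$. There are $p_0,\delta_1>0$, depending only on $d$ and $\ep$, such
that the following holds if $p\ge p_0$ and $n$ is large enough. Let
$1\le r\le n/2$ and $r'=r+\lfloor\ep n\rfloor$. Let $\nu$ be a $U_n$-invariant
probability measure on $X$, and write $P_{G_{r'}}\nu=f_1+f_2$. Then
$$\|P_{G_r}\nu-1\|_1\le 2n\,\big(q^{-\delta_1n}\|f_1\|_\infty+\|f_2\|_1\big).$$
\end{prop}

We first set up the notation. Let $l<d$ be the largest integer with $e^l\ne0$.
Then $\|u_s\|\le\max\{1,|s|^l\}$, and $|s|^l=O(\|u_s\|)$. Let
$\tau=\lfloor\ep n/8d\rfloor$. The left hand side above is nondecreasing in $r$.
So we may replace $r$ by $\max\{r,\tau\}$ without changing $r'$, and we still have
$r'-r\ge4l\tau$. Put
$$i_*=\lfloor(r-\tau)/l\rfloor,\qquad\sigma=\lfloor\tau/2l\rfloor.$$
For $0\le i\le i_*+\sigma$, let $J_i$ be the group generated by the
$U_i$-conjugates of $G_r$. Let $\n_i$ be the Lie $\OO$-algebra generated by
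$\Ad(U_i)\,t^{-r}\g(\OO)$. Note that $J_0=G_r$.

Let $\mathfrak b$ be the $\OO$-span of the sets $t^{-r}u\,M_d(\OO)\,u'$ with
$u,u'\in U_{i_*+\sigma}$. Such elements $u$ have norm at most $q^{r-\tau/2}$, so
$$\mathfrak b^2\subset t^{-\lfloor\tau/2\rfloor}\mathfrak b,\qquad
t^{-r}M_d(\OO)\subset\mathfrak b\subset t^rM_d(\OO).$$
Hence $1+\mathfrak b$ is a compact group containing all the $J_i$. Let
$\mathfrak c=t^{-3n}\mathfrak b$. The group $G\cap(1+\mathfrak c)$ is contained in
$G_{r'}$, and is normalized by $U_{i_*+\sigma}$ and by the $J_i$. There is
$m_0=m_0(d,\ep)$ such that
\begin{equation}\label{nilp}
u\,\mathfrak b^{m_0+1}u^{-1}\subset\mathfrak c\quad\text{for all }u\in U_n.
\end{equation}

Assume that $p>m_0$. The exponential, truncated in degree $m_0$, gives the Lazard
correspondence between Lie subrings of $\mathfrak b/\mathfrak c$ and subgroups of
$(1+\mathfrak b)/(1+\mathfrak c)$ \cite[Ch.~9--10]{Kh}. It respects the lower
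central series $(C^m)_{m\ge1}$, and it matches $m$-fold brackets with $m$-fold
commutators modulo $C^{m+1}$. The identity
$\det\circ\exp=\exp\circ\operatorname{tr}$ holds up to degree $m_0$. So for
$j\ge r$, the sets $G_j$ and $\exp(t^{-j}\g(\OO))$ agree modulo
$\mathfrak b^{m_0+1}$. Therefore $J_i$ corresponds to $\n_i$.

The map $s\mapsto\Ad(u_s)$ is polynomial of degree at most $2l<p$. Hence $\n_i$
is stable under $\partial=t^i\operatorname{ad}e$, and
\begin{equation}\label{drift}
\Ad(u)Y\in Y+t^{2lj}\partial\n_i\qquad(Y\in\n_i,\ j\ge0,\ u\in U_{i+j}).
\end{equation}
Together with \eqref{nilp} and $r'-r\ge4l\tau$, this gives
\begin{equation}\label{conj}
u\,G_{r'}u^{-1}\subset J_i\qquad(0\le i\le i_*,\ u\in U_{i+2\tau}).
\end{equation}

\begin{lemm}\label{middle}
For $0\le i<i_*$, the operator $(P_{J_i}-P_{J_{i+1}})P_{U_{i+\sigma}}$ has norm
$O(q^{-\delta_2n})$ on $L^2(X)$, where $\delta_2=\delta_2(d,\ep)>0$.
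\end{lemm}

\begin{proof}
We may work in the space of vectors fixed by $G\cap(1+\mathfrak c)$. Write
$J=J_i$ and $\n=\n_i$. Put $\sigma_{m_0}=\sigma$ and
$\sigma_{m-1}=\lfloor\sigma_m/4lm_0\rfloor$ for $1\le m\le m_0$. All these
integers are at least a constant multiple of $n$. Let
$Z_m=C^m(J_{i+\sigma_{m-1}})$. The group $Z_{m_0+1}$ acts trivially.

Let $w_{m_0}$ be a unit vector fixed by $U_{i+\sigma}$, and put
$w_{m-1}=P_{Z_m}w_m$. Then $w_m$ is fixed by $U_{i+\sigma_m}$ and by $Z_{m+1}$. In
particular $w_0$ is fixed by $J_{i+1}$, so it is killed by $P_J-P_{J_{i+1}}$. It
suffices therefore to bound each $\|P_J(w_m-w_{m-1})\|$.

Fix $m$, let $\widetilde J=J_{i+\sigma_m}$, and restrict to the vectors fixed by
$C^{m+1}(\widetilde J)$. There $C^m(\widetilde J)$ commutes with $\widetilde J$,
and the space splits according to its characters $\chi$. Write $\|\cdot\|_\chi$
for the operator norm on the $\chi$-eigenspace. Consider the orthogonal
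projections $\Pi=P_J(1-P_{Z_m})$ and $\Pi_s=u_s\Pi u_s^{-1}$, for
$|s|\le q^{i+\sigma_m}$. They preserve the eigenspaces, and the $u_s$ permute
them. Hence
\begin{equation}\label{cotlar}
\|\Pi w_m\|^4\le\|\E_s\Pi_s\|^2
\le\max_\chi\E_{s,s'}\|\Pi_s\Pi_{s'}\|_\chi
\le\max_\chi\E_s\|\Pi\,\Pi_s\|_\chi.
\end{equation}
Fix $\chi$ such that $\Pi$ is nonzero on its eigenspace. Then $\chi$ is trivial
on $C^m(J)$ and nontrivial on $Z_m$. With $J^s=u_sJu_s^{-1}$, we have
$\|\Pi\,\Pi_s\|_\chi\le\|P_{J^s}P_J\|_\chi$.

Let $v$ be a unit vector of this eigenspace fixed by $J$. For $g\in\widetilde J$,
$$|\langle gv,v\rangle|^2\le\|P_Jgv\|^2
=\E_{a\in J}\langle g^{-1}a^{-1}ga\,v,v\rangle.$$
Start from $\|P_{J^s}v\|^2=\E_{g\in J^s}\langle gv,v\rangle$, and apply this
inequality and Cauchy--Schwarz $m-1$ times. With left-normed commutators, we get
\begin{equation}\label{weyl}
\|P_{J^s}P_J\|_\chi^{2^m}\le
\E_{g\in J^s}\,\E_{a_2,\dots,a_m\in J}\ \chi([g,a_2,\dots,a_m]).
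\end{equation}

Fix a character $\psi$ of $\Kh$ which is trivial on $\OO$ but not on $t\OO$.
Under the Lazard correspondence, $\chi$ becomes $\psi\circ\lambda$ for some linear
form $\lambda$ on $\g(\Kh)$. This character is trivial on an $\OO$-module exactly
when $|\lambda|\le1$ on it. For $Y=(Y_1,\dots,Y_m)\in\n^m$, put
$$F(s,Y)=\lambda([\Ad(u_s)Y_1,Y_2,\dots,Y_m]).$$
The right hand side of \eqref{weyl} is $\E_Y\psi(F(s,Y))$. Averaging first over
$Y_1$ shows that it is at most the proportion of the $Y$ with $|F(s,Y)|\le1$.

Modulo $C^{m+1}$, the module $C^m(\n_{i+\sigma_{m-1}})$ is spanned by $m$-fold
brackets of elements of $\Ad(U_{i+\sigma_{m-1}})\n$. So $|\lambda|>1$ on one of
these brackets, whereas $|\lambda|\le1$ on $C^m(\n)$. Expand this bracket by
\eqref{drift}. We find an $m$-fold bracket of elements of $\n$, one of them in
$\partial\n$, on which $|\lambda|\ge q^{-2lm\sigma_{m-1}}\ge q^{-\sigma_m/2}$. By
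the Jacobi identity, we may assume that it has the form
$[\partial Y_1,Y_2,\dots,Y_m]$. The value of $\lambda$ on it is the coefficient of
$s/t^i$ in $F(s,Y)$.

Hence $F$, as a polynomial on the polydisc $t^{i+\sigma_m}\OO\times\n^m$, has norm
at least $q^{\sigma_m/2}$. Its degree and number of variables are bounded in
terms of $d$ and $\ep$. By (R), the proportion of the $(s,Y)$ with $|F|\le1$ is
$O(q^{-\alpha\sigma_m})$, with $\alpha=\alpha(d,\ep)>0$. The lemma now follows
from \eqref{weyl}, Jensen's inequality and \eqref{cotlar}.
\end{proof}

\begin{lemm}\label{last}
On the space $L^2_0(X)$ of functions with zero mean, $P_{G_r}P_{U_{i_*+2\tau}}$
has norm $O(q^{-\tau/8})$.
\end{lemm}

\begin{proof}
We first show that $\|P_{G_r}gP_{G_r}\|\le2q^{-j/2}$ whenever $j\ge0$ and
$\|g\|\,\|g^{-1}\|\ge q^{2r+2j}$. This is the classical argument with
$\SL_2\ltimes\Kh^2$ (see \cite{HT}). By the Cartan decomposition, we may assume
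that $g$ is diagonal with $|g_{11}/g_{22}|\ge q^{2r+2j}$.

By the Howe--Moore theorem, the group $1+\Kh E_{13}+\Kh E_{23}$ fixes no nonzero
vector of $L^2_0(X)$. So its spectral measures live on $\Kh^2-\{0\}$. Let
$\theta\in\Kh\cup\{\infty\}$ be the ratio of the first coordinate to the second.
Let $v,v'$ be unit vectors fixed by $G_r$. The vector $v$ is fixed by $1+sE_{21}$
for $|s|\le q^{-r}$, and this element translates $\theta$ by $\pm s$. So $v$ gives
mass at most $q^{-j}$ to $\{|\theta|\le q^{-r-j}\}$. Likewise $gv'$ is fixed by
$1+sE_{12}$ for $|s|\le q^{r+2j}$, so it gives mass at most $q^{-j}$ to
$\{|1/\theta|\le q^{r+j}\}$. These two sets cover $\Kh^2-\{0\}$. Hence
$|\langle gv',v\rangle|\le2q^{-j/2}$.

Outside a proportion $O(q^{-\tau/2})$ of $U_{i_*+2\tau}$, we have
$|s|\ge q^{i_*+3\tau/2}$, hence $\|u_s\|\,\|u_s^{-1}\|\ge q^{2r+\tau-O(1)}$. So
$P_{G_r}P_{U_{i_*+2\tau}}P_{G_r}$ has norm $O(q^{-\tau/4})$, as required.
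\end{proof}

\begin{proof}[Proof of Proposition \ref{spectral}]
Let $S_i=P_{J_i}-P_{J_{i+1}}$ for $i<i_*$, and let
$S_{i_*}f=P_{J_{i_*}}f-\int f\,d\mu$. Then
$P_{G_r}\nu-1=\sum_{i=0}^{i_*}S_i\nu$. By \eqref{conj}, we have
$S_iP_{U_{i+2\tau}}=S_iP_{U_{i+2\tau}}P_{G_{r'}}$. As $i+2\tau\le n$, the measure
$\nu$ is invariant under $U_{i+2\tau}$, so
$$S_i\nu=S_iP_{U_{i+2\tau}}(f_1+f_2).$$
The operator $S_iP_{U_{i+2\tau}}$ has norm at most $2$ on $L^1$. By Lemmas
\ref{middle} and \ref{last}, it has norm at most $q^{-\delta_1n}$ on $L^2$, for a
suitable $\delta_1$ and large $n$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutoff}]
We may assume that $\ep<1$. Let $x=g\Gamma$ and $\phi(z)=u_{t^nz}\,g$. At level
$r$, Equation \eqref{defV} reads
\begin{equation}\label{Vunip}
V_\h=\max\big\{q^{-c_\h r}H_n(\h),\ q^{\,n-(c_\h-1)r}\Delta_n(\h)\big\}.
\end{equation}
All the levels used below are at most $2n$. So $\ell\le(d+2)n$ for large $n$.

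For (2), it suffices to treat $r=\lceil\rho_n(x)+\ep n\rceil$. If $\h$ realizes
the minimum defining $\rho_n(x)$, then $V_\h\le q^{-\ep n}$, since $c_\h\ge2$.
Theorem \ref{volume} gives the result when $q$ is large.

For (1), apply Section \ref{sec:destab} at the level
$r'=r+\lfloor\ep n\rfloor\le\rho_n(x)$. By \eqref{Vunip}, we have $V_\h\ge1$ for
every $\h\in\HH$. By \eqref{hV}, we get $V_{\mathfrak w}\ge q^{-C}$ for every
subspace $\mathfrak w$ of $\g(K)$.

Here $\Ad(\phi(z))\LL_z$ is generated by the fixed lattice
$\LL=t^{-r'}\g(\OO)+t^n\OO e$. Give the dual of $\g(\Kh)$ the norm
$\sup_\LL|\cdot|$, and consider the lattices $\Ad^*(\phi(z))\,\g(A)^*$. The
primitive submodule annihilating $\mathfrak w$ has covolume
$q^{\deg(\T_z/\mathfrak w)}$, whose maximum over $z\in\OO$ is $V_{\mathfrak w}$.
So (N) applies. Outside a proportion $O(q^{-\alpha m})$ of the $z\in\OO$, these
lattices have no nonzero vector of norm at most $q^{-m}$. For such $z$, all the
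summands of $\T_z$ have degree greater than $-m$, so $h^1(\T_z)\le Nm$.

By Lemma \ref{density}, we can write $P_{G_{r'}}\nu_n=f_1+f_2$ with
$$\|f_1\|_\infty\le(q\,2^\ell)^Cq^{Nm},\qquad\|f_2\|_1=O(q^{-\alpha m}).$$
Take $m=\lfloor\delta_1n/2N\rfloor$, and take $p_0$ so large that
$2^{C\ell}\le q^{\delta_1n/4}$. Then Proposition \ref{spectral} gives
$\|P_{G_r}\nu_n-1\|_1\le q^{-\delta n}$ for a suitable $\delta$ and large $n$. This
norm is the sum in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loglaw}]
Apply Theorem \ref{cutoff} with $r=\lceil\rho_n(x)+\ep n\rceil$, and with
$r=\lfloor\rho_n(x)-\ep n\rfloor$ when this is positive. For large $n$, the set of
the $y$ with $|-\log_q\dist(U_nx,y)-\rho_n(x)|>\ep n+1$ has measure at most
$2q^{-\delta n}$. The Borel--Cantelli lemma concludes.
\end{proof}

\section{An application to non-Archimedean Diophantine approximation}

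Let $d=3$, $e=E_{12}+E_{23}$ and $a=\operatorname{diag}(t,1,t^{-1})$, so that
$au_sa^{-1}=u_{ts}$. The group $\{u_s:s\in\Kh\}$ is the stabilizer of
$(Q_0,L_0)$ in $G$. Let $(Q,L)=(Q_0,L_0)\circ g$ be as in Theorem \ref{pairs}, and
let $x=g\Gamma$.

\begin{prop}\label{seventh}
If $p$ is large, then $\limsup_{n\to+\infty}\rho_n(x)/n=1/7$.
\end{prop}

\begin{proof}
Let $v\in A^3-\{0\}$, with $\beta=\|a^{-n}gv\|\le1$. Then $\|v\|=O(q^n\beta)$,
$|Q(v)|\le\beta^2$ and $\|v\|\,|L(v)|=O(\beta^2)$. By \eqref{dioph}, we get
$\beta\ge q^{-o(n)}$. By reduction theory, it follows that
\begin{equation}\label{sublinear}
\|a^{-n}g\,w\|\ge q^{-o(n)}
\end{equation}
uniformly over the nonzero integral vectors $w$ of any fixed representation.

For large $p$, the exterior powers of $\g$ split over $\mathbb F_p$ into
irreducible representations $E_l$ of $\operatorname{SO}(Q_0)$, of dimension
$2l+1$. We have $\g=E_1\oplus E_2$, where $E_1=\mathfrak{so}(Q_0)$ and $E_2$ is
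not a subalgebra. For $v\in E_l$, the top weight coordinate of $u_zv$ is a
polynomial in $z$ of norm $\|v\|$. Hence
\begin{equation}\label{expand}
\max_{z\in\OO}\|a^nu_zv\|=q^{ln}\|v\|.
\end{equation}

We always have $\rho_n(x)\le n/7$. Suppose that $\rho_n(x)<\theta n$ for all large
$n$, with $\theta<1/7$. Let $\h_n$ realize the minimum defining $\rho_n(x)$. It is
nonzero, so its codimension $c_n$ is at most $7$. Put $v_n=a^{-n}g\,w_{\h_n}$.
Then
\begin{equation}\label{small}
\max_{z\in\OO}\|a^nu_zv_n\|=H_n(\h_n)<q^{c_n\theta n}.
\end{equation}
By \eqref{expand}, the components of $v_n$ with $l\ge1$ have norm at most
$q^{(7\theta-1)n}$. By \eqref{sublinear}, they are negligible compared with $v_n$.
So every limit of the subalgebras $a^{-n}g\,\h_n$ is a proper nonzero subalgebra
invariant under $\operatorname{SO}(Q_0)$, hence equals $E_1$.

Thus for large $n$, we have $c_n=5$, and $a^{-n}g\,\h_n$ is the graph of a linear
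map $f_n:E_1\to E_2$, with $f_n\to0$. View $\operatorname{Hom}(E_1,E_2)$ as a
summand of $\bigwedge^3\g$, and let $w_0$ generate $\bigwedge^3E_1$. Then
$$v_n=\alpha_n\big(w_0+f_n+O(\|f_n\|^2)\big)$$
for some scalar $\alpha_n$. Since its graph is a subalgebra, $f_n$ is within
$O(\|f_n\|^2)$ of a cocycle. For large $p$, the cocycles are the coboundaries,
which form a copy of $E_2$. So \eqref{expand} and \eqref{small} give
$$|\alpha_n|=O(q^{5\theta n}),\qquad|\alpha_n|\,\|f_n\|=O(q^{(5\theta-2)n}).$$
Hence the element $v_n\wedge av_{n+1}=a^{-n}g\,(w_{\h_n}\wedge w_{\h_{n+1}})$ of
$\bigwedge^2(\bigwedge^3\g)$ has norm $O(q^{(10\theta-2)n})$. By
\eqref{sublinear}, it vanishes for large $n$. So $\h_n$ is eventually equal to a
fixed $\h$.

By \eqref{small}, the polynomial $s\mapsto u_sg\,w_\h$ grows sublinearly, so it is
constant. The algebra $\h$ has conjugates arbitrarily close to
$\mathfrak{so}(Q_0)$. So its Killing form is nondegenerate and it acts absolutely
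irreducibly. Hence it preserves a nonzero quadratic form $Q_1$ over $K$, which is
unique up to scalars. The unipotent elements $g^{-1}u_sg$ normalize $\h$, so they
fix $Q_1$. But the forms that they all fix are the linear combinations of $Q$ and
$L^2$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Write $(Q',L')=(Q_0,L_0)\circ g'$. By Theorem \ref{loglaw} and Proposition
\ref{seventh}, for almost every $g'$ there are infinitely many $n$ such that
$$u\,g\,\gamma=\kappa\,g'\quad\text{with }u\in U_n,\ \gamma\in\Gamma,\
\|\kappa-1\|\le q^{-(1/7-2\ep)n}.$$
Then $\|\gamma\|=O(q^{2n})$ and $(Q,L)\circ\gamma=(Q_0,L_0)\circ\kappa g'$. If
$(Q',L')$ is not in the countable orbit of $(Q,L)$, infinitely many distinct
$\gamma$ occur. This gives the lower bound.

Conversely, the orbit map $G\to\mathcal P$ is a submersion. So a solution $\gamma$
with exponent $\omega>0$ and large norm gives a relation $u_sg\gamma=\kappa g'$,
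with $\|\kappa-1\|=O(\|\gamma\|^{-\omega})$ and $|s|^2$ comparable to
$\|\gamma\|$. The set $U_nx$ meets at most $q^{n+r}$ balls of radius $q^{-r}$, so
$\mu(G_rU_nx)=O(q^{n-7r})$. By the Borel--Cantelli lemma, if $\omega>1/14$, then
for almost every $g'$ there are only finitely many solutions.
\end{proof}

\end{document}
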